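\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,float,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\newcommand{\SE}{{\normalfont\textsc{SampleEndpoint}}}
\newcommand{\EFT}{{\normalfont\textsc{EndpointFromTrees}}}
\newcommand{\ST}{{\normalfont\textsc{SampleTree}}}

\title{Sampling Endpoints of Arbitrarily Long Random Walks\\ in One Pass}
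\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known single pass streaming algorithms for random walks pay for the length $k$
of the walk. In random order streams their space is at least exponential in $k$.
In adversarial streams it is $\wt O(n\sqrt k)$ for an undirected graph on $n$
vertices, which is optimal if the whole walk has to be output. The main
applications, such as PageRank and return probabilities, need only the vertex
where the walk ends.

We show that the endpoint can be sampled in space that does not depend on $k$.
After one pass over an undirected graph, using $n\cdot\polylog(n/\e)$ bits, our
algorithm accepts any start vertex and any length $k$, and samples the endpoint
of the $k$-step walk up to total variation error $\e$. The stream may be
adversarially ordered and may contain deletions. The space is optimal up to the
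polylogarithmic factor, even for random order streams and a random start. For
directed graphs we prove a nearly tight bound of $\Omega(n\min\{k,n\})$ bits,
again for random order and a random start. Together these results answer a
question of Jin [ITCS~'19].
\end{abstract}

\section{Introduction}

Simulating a random walk on a graph that arrives as a stream of edges is
difficult because each step depends on the previous one, and the edges needed for
a step may have gone by before the algorithm learns that it needs them. Das
Sarma, Gollapudi and Panigrahy~\cite{DGP11} simulated a $k$-step walk on $n$
vertices with near-linear space and $\wt O(\sqrt k)$ passes. For a single pass,
Jin~\cite{Jin19} showed that outputting the walk takes $\wt\Theta(n\sqrt k)$
space in undirected graphs and $\wt\Theta(nk)$ space in directed graphs, until
these bounds reach $n^2$.

Kallaugher, Kapralov and Price~\cite{KKP22} went below linear space by assuming
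that both the order of the edges and the start vertex are random. Their
algorithm uses $(1/\e)^{O(k)}2^{O(k^2)}$ words per walk and applies for
$k=O(\sqrt{\log n})$. Later lower bounds~\cite{CKKP22,AS23} confirm that sublinear
space is confined to very short walks. For long walks, no known one pass
algorithm did better than storing the graph once $k\ge n^2$, in any order.

These algorithms produce the entire trajectory. However, both applications
in~\cite{KKP22}, return probabilities and PageRank, look only at where a walk
begins and ends, and so does the estimation of the $k$-step distribution
in~\cite{DGP11}. Panigrahy~\cite{Pan09} asked for the streaming complexity of
approximating this distribution and of finding its most likely vertices. Jin's
lower bounds read information off the intermediate vertices, and he asked what
happens when only the last vertex is required~\cite{Jin19}.

We show that for undirected graphs the dependence on the length then disappears.
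One pass and near-linear space suffice for every $k$, with inverse polynomial
error and with no assumption on the order. For directed graphs, we show that the
last vertex is essentially as expensive as the whole walk.

\paragraph{Our results.} Let $p^k_s$ denote the distribution of the simple
(non-lazy) random walk from $s$ after exactly $k$ steps.

\begin{definition}[Endpoint sampler]\label{def:sampler}
A \emph{$(b,\e)$-endpoint sampler} reads a graph stream once and then answers $b$
queries $(s_1,k_1),\dots,(s_b,k_b)$, each with a vertex. A query may depend on
earlier answers. For every stream and every query strategy, the sequence of
answers must be within total variation distance $\e$ of the sequence obtained by
answering each query $(s_i,k_i)$ with a fresh sample from $p^{k_i}_{s_i}$.
\end{definition}

\paragraph{Main result.} The lengths in Definition~\ref{def:sampler} are
unrestricted, and they do not appear in our space bound.

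\begin{theorem}\label{thm:main}
For all $n$, $b$ and $\e\in(0,1/2)$ there is a $(b,\e)$-endpoint sampler for
$n$-vertex undirected graphs that uses $nb\cdot\polylog(nb/\e)$ bits. The stream
may be in any order and may contain deletions.
\end{theorem}

Thus $n\cdot\polylog n$ bits give a sample with error $n^{-100}$. To our
knowledge, the best previous one pass bound for long walks was Jin's
$\wt O(n\sqrt k)$, even for constant error. By chaining queries, one can also
observe a single walk at any $b$ times. The theorem extends to weighted graphs
(Remark~\ref{rem:weights}).

\paragraph{Transition probabilities and PageRank.} The personalized PageRank
vector of $u$ with reset probability $\alpha$ is
$\mathrm{pr}_{\alpha,u}=\sum_{k\ge0}\alpha(1-\alpha)^kp^k_u$.

\begin{corollary}\label{cor:apps}
For every $\e\in(0,1/2)$ there is a one pass algorithm for undirected graphs that
uses $n\e^{-2}\polylog(n/\e)$ bits and has the following guarantee. Given any
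$k\ge0$, $\alpha\in(0,1)$ and $Y\subseteq V$ after the stream, with probability
at least $1-1/n$ it estimates all of
\[
p^k_u(v),\quad p^k_u(Y),\quad \mathrm{pr}_{\alpha,u}(v),\quad
\mathrm{pr}_{\alpha,u}(Y)\qquad(u,v\in V)
\]
to within additive error $\e$.
\end{corollary}

This finds the likely endpoints from every start vertex at once. Averaging over
$u$ gives the two quantities estimated in~\cite{KKP22}, the average return
probability and the PageRank of a set, now for all $k$ and all $\alpha$. The proof
is in Appendix~\ref{app:cor}.

\paragraph{Random spanning trees.} Our algorithm is built on a one pass sampler
for spanning trees. For a connected weighted graph $H$, let $\Tc(H)$ be the
distribution that gives each spanning tree probability proportional to the
product of its edge weights.

\begin{theorem}\label{thm:tree}
For every $\delta\in(0,1/2)$ there is an algorithm that reads an $n$-vertex
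undirected graph $X$ in one pass, with deletions allowed, using
$n\cdot\polylog(n/\delta)$ bits, and has the following guarantee. Given
afterwards any set $F$ of further edges with positive weights such that $X\cup F$
is connected, its output is within total variation distance $\delta$ of
$\Tc(X\cup F)$.
\end{theorem}

\paragraph{Lower bounds.} For directed graphs, \cite{KKP22} proved an $\Omega(n)$
bound in random order streams. We strengthen it by the full factor $\min\{k,n\}$.
In the next two theorems, the output distribution is taken over both the order of
the stream and the coins of the algorithm.

\begin{theorem}\label{thm:directed}
Let $k\ge30$. Suppose that an algorithm reads any $n$-vertex directed graph in
random order and outputs a vertex within total variation distance $1/20$ of the
endpoint of the $k$-step walk from a uniformly random vertex. Then it uses
$\Omega(n\min\{k,n\})$ bits.
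\end{theorem}

This is tight up to a factor $O(\log n)$, since one can store either $k$ random
out-neighbors of each vertex or the adjacency matrix. For undirected graphs,
neither factor of $nb$ in Theorem~\ref{thm:main} can be removed.

\begin{theorem}\label{thm:undirected}
For undirected graphs in random order:
\begin{enumerate}
\item the task of Theorem~\ref{thm:directed} requires $\Omega(n)$ bits for every
$k\ge n^4$;
\item every $(b,1/20)$-endpoint sampler uses $\Omega(n\min\{b,n\})$ bits.
\end{enumerate}
\end{theorem}

We have not optimized the polylogarithmic factors, which are large. We also leave
open the cost of observing one walk at $b\le n$ arbitrary times, which lies
between $\Omega(n\sqrt b)$~\cite{Jin19} and $\wt O(nb)$.

\subsection{Algorithmic Techniques}

A first idea is to compute a spectral sparsifier and walk on it. The spectral
guarantee alone is too weak for this. A sparse expander approximates the complete
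graph, but one step on it is almost maximally far from one step on the complete
graph in total variation. A sampler therefore has to be correct on average over
the randomness of what it stores. Sampling edges gives an unbiased estimate of the
Laplacian, but a long walk reuses the sampled edges, and the bias comes back.

\paragraph{Walks of geometric length.} There is a sparse object that has no such
bias. Join every vertex $v$ to a new vertex $\rho$ by an edge of weight
$q\,d(v)$, and draw a random spanning tree. By Wilson's theorem~\cite{Wil96}, the
path from $s$ to $\rho$ in the tree is a loop-erased random walk. Its last vertex
before $\rho$ is therefore distributed exactly as the endpoint of a walk of
geometric length with mean $1/q$. The tree has $n$ edges however small $q$ is.

Deleting $\rho$ from the tree partitions the vertices. Let $\Pi$ be the matrix
that moves from a vertex to a degree-weighted random vertex of the same part. It
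is an unbiased estimate of the transition matrix of the geometric walk. We will
use that $\Pi$ is both a stochastic matrix and an orthogonal projection.

\paragraph{Sampling the tree.} During the stream we collect logarithmically many
independent edge samples, in which edges are kept with probability proportional to
their effective resistance. Afterwards we repeatedly add a fresh sample to the
current tree and draw a new tree from the reweighted union. This preserves the
target distribution, and it halves the expected distance between two coupled
runs. Adding $\rho$ can only lower resistances, so the same samples work for every
$q$. This is why the length can be chosen after the stream.

\paragraph{Fixing the length.} Concatenating $N$ geometric walks gives a length
that is concentrated but still random. The resulting bias decays only like $1/N$,
as does the error in $(1+x/N)^{-N}\approx e^{-x}$. Polynomial extrapolation
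cancels the bias to high order, but it has coefficients of both signs. It yields a
random vector with almost the right expectation, and one cannot sample from a
vector with negative entries. The main technical step of the paper is to
extrapolate without creating negative mass.

We take $2N$ independent projections and form
\[
A(\theta)=\prod_{i=1}^{N}\bigl((1-\theta)I+\theta\Pi_i\bigr),\qquad
B(\theta)=\prod_{i=N+1}^{2N}\bigl(\theta I+(1-\theta)\Pi_i\bigr).
\]
For each $\theta\in[0,1]$, the stochastic matrix $A(\theta)B(\theta)$ performs $N$
geometric walks on average. The parameter only moves time from one half to the
other. We cancel the bias by adding derivative terms $A^{(j)}(\theta)B(\theta)$,
whose coefficients are of order $(2/\sqrt N)^j$.

It remains to show that the main term dominates these corrections in every entry.
Since the $\Pi_i$ are orthogonal projections, $A$ and $B$ are contractions for all
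$\theta$ in a complex disc. Their entries are therefore very close to polynomials
of degree $\ell=O(\log(n/\e))$, whatever the value of $N$. The derivative of such a
polynomial can be much larger than its value, but only close to a root. After
\emph{averaging over $\theta$}, each derivative costs just a factor $O(\ell^3)$.
Hence $N=O(\ell^6)$ suffices, for every outcome of the trees.

\subsection{Lower Bound Techniques}

As in~\cite{KKP22}, we reduce from Indexing and route almost every walk through
one hub vertex. In our instance the walk returns to the hub every three steps. One
edge selects a row of a bit matrix, each lap tests a random entry of that row, and
a second edge makes one column lead to a sink. The endpoint thus reveals one of
$\Omega(nk)$ bits when $k\le n$. With constant probability, the edge holding that
bit arrives in the first half of the stream and both selecting edges arrive in the
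second half.

\subsection{Related Work}

The closest results are those of~\cite{DGP11,Jin19,KKP22} described above. Chen et
al.~\cite{CKPSSY21} showed that $\wt\Theta(n\sqrt k)$ is the two pass complexity of
outputting a walk in a directed graph. Sparsifiers that preserve powers of the
transition matrix in spectral senses are known~\cite{APPSV23}, but they do not give
total variation guarantees from a single vertex. Rational approximation reduces
heat kernels to Laplacian systems~\cite{OSV12}. Solving those systems accurately
by preconditioned iteration takes a new pass for each iteration.

Several ingredients of our proof come from earlier work. The relation between
rooted forests and geometric walks is classical~\cite{Wil96,CS97,AG18}, and the
estimator $\Pi$ is due to Pilavc{\i} et al.~\cite{PABT21}. The Markov chain behind
Theorem~\ref{thm:tree} is a version of the domain sparsification of Anari and
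Derezi\'nski~\cite{AD20} and of Anari, Liu and Vuong~\cite{ALV22}, who used it to
sample spanning trees in $\wt O(n)$ time after preprocessing. We give a short
coupling analysis, and we supply its samples by the sketching method of Kapralov et
al.~\cite{KLMMS17}. The difficulty of making unbiased estimators nonnegative is
well known in Monte Carlo methods~\cite{JT15}. Lemma~\ref{lm:markov} is a weighted
Markov inequality, a classical type of estimate~\cite{BE95}, and we prove the form
that we need.

\section{Basic Definitions and Claims}

\paragraph{Basic notation.} Let $G=(V,E)$ be a simple undirected graph on $n$
vertices, with degrees $d(v)$ and transition matrix $P$, so that
$p^k_s=P^k(s,\cdot)$. Isolated vertices can be recognized from their degrees and
set aside, so we assume there are none. We write $[a]=\{1,\dots,a\}$ and $Q=P^2$.

We give $\mathbb C^V$ the inner product $\sum_vd(v)f(v)\overline{g(v)}$, and
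$\|\cdot\|$ denotes the corresponding operator norm. The matrix $P$ is
self-adjoint, and the eigenvalues of $Q$ lie in $[0,1]$. Applying a matrix $M$ to
the indicator of $v$ gives $d(u)|M(u,v)|^2\le\|M\|^2d(v)$. Hence
\begin{equation}\label{eq:entry}
|M(u,v)|\le\sqrt n\,\|M\|\qquad\text{and}\qquad\|M(u,\cdot)\|_1\le n^{3/2}\|M\|.
\end{equation}

The \emph{double cover} $G^\times$ has vertices $v$ and $v'$ for each $v\in V$, and
unit weight edges $uv'$ and $vu'$ for each $uv\in E$. We use it to keep track of
parity. For $q>0$, the graph $G_q$ consists of $G^\times$, a new vertex $\rho$, and
an edge $v\rho$ of weight $q\,d(v)$ for each unprimed $v\in V$. It is connected.

\begin{claim}\label{cl:gap}
Every eigenvalue of $P$ other than $\pm1$ has absolute value at most $1-1/(4n^3)$.
\end{claim}
\begin{proof}
The eigenvalues of the walk on $G^\times$ are those of $P$ and their negatives. A
connected graph has spectral gap at least
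$1/(\text{diameter}\cdot\text{volume})$~\cite[Lemma 1.9]{Chu97}. Each component of
$G^\times$ has diameter at most $2n$ and volume at most $2n^2$.
\end{proof}

For a weighted graph $H$, let $L_H$ be its Laplacian and $R_H(e)$ the effective
resistance between the ends of a pair $e$. We use three standard facts about
spanning trees, all of which can be found in~\cite[Chapters 2, 4 and 10]{LP16}.

\begin{fact}\label{fact:trees}
Let $H$ be a connected graph with weights $w$, and let $T\sim\Tc(H)$.
\begin{enumerate}
\item (Wilson~\cite{Wil96}.) The path in $T$ from $u$ to $v$ is distributed as the
loop erasure of the weighted random walk from $u$, stopped when it first reaches
$v$.
\item (Kirchhoff, Rayleigh.) $\Pr[e\in T]=w_eR_H(e)$, and adding edges to $H$ does
not increase any effective resistance.
\item (Feder and Mihail~\cite{FM92}, with Strassen's theorem.) If $e$ is not a
bridge, then a tree $T_1$ conditioned on containing $e$ and a tree $T_0$
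conditioned on avoiding $e$ can be coupled so that
$T_1\setminus\{e\}\subseteq T_0$.
\end{enumerate}
\end{fact}

\subsection{Stream Model}

The vertex set is known in advance. The stream is a sequence of edge insertions
and deletions that keeps the graph simple, and it is fixed independently of the
coins of the algorithm. Our space bounds include all stored random bits. In the
lower bounds there are only insertions, and the edges arrive in the order of
independent uniform timestamps in $[0,1]$.

A \emph{neighbor sampler} for $v$ with error $\delta$ outputs, at the end of the
stream, a vertex within total variation distance $\delta$ of a uniform neighbor of
$v$. An $\ell_0$-sampler~\cite{JST11} does this with $\polylog(n/\delta)$ bits.

\subsection{Algorithm}

We describe the algorithm for one query. Its parameters are
\begin{equation}\label{eq:params}
\ell=\lceil\log_2(12n^3/\e)\rceil,\qquad\Lambda=1024\,\ell^3,\qquad
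N=(1000\Lambda)^2,\qquad\delta=\frac{\e}{8N}.
\end{equation}
Short walks are simulated one step at a time. Long walks are handled by \EFT.

\begin{algorithm}[H]
\caption{\SE: answer one query $(s,k)$ with error $\e$}\label{alg:main}
\begin{algorithmic}[1]
\Statex \textbf{During the stream,} maintain independently:
\State the degree of every vertex
\State $2N$ neighbor samplers with error $\delta$ for every vertex
\State $2N$ copies of Theorem~\ref{thm:tree} with error $\delta$, on $G^\times$
together with the isolated vertex $\rho$
\Statex \textbf{On the query $(s,k)$:}
\If{$k>4n^3\ell+1$}
\State replace $k$ by the element of $\{4n^3\ell,\,4n^3\ell+1\}$ of the same
parity\label{line:cap}
\EndIf
\If{$k<2N$}
\State walk from $s$, taking step $i$ with the $i$th sampler of the current vertex
\State \Return the vertex reached after $k$ steps
\EndIf
\State $t\gets\lfloor k/2\rfloor$, \ $q\gets N/t$
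\State obtain spanning trees $T_1,\dots,T_{2N}$ of $G_q$, taking $F$ to be the
edges at $\rho$
\State $y\gets\EFT(s,t,T_1,\dots,T_{2N})$
\State \Return $y$ if $k$ is even, and the output of the first sampler of $y$ if
$k$ is odd
\end{algorithmic}
\end{algorithm}

\paragraph{Overview of \EFT.} Let $t\ge N$ and $q=N/t\le1$. For a spanning tree
$T$ of $G_q$, the components of $T-\rho$ induce a partition of the unprimed
vertices $V$. Writing $C(u)$ for the part containing $u$, define
\[
\Pi_T(u,v)=\frac{d(v)}{\sum_{x\in C(u)}d(x)}\quad\text{if }v\in C(u),\qquad
\Pi_T(u,v)=0\quad\text{otherwise}.
\]
With $\Pi_i=\Pi_{T_i}$ and products taken from left to right, let
\begin{equation}\label{eq:AB}
A(\theta)=\prod_{i=1}^{N}\bigl((1-\theta)I+\theta\Pi_i\bigr),\qquad
B(\theta)=\prod_{i=N+1}^{2N}\bigl(\theta I+(1-\theta)\Pi_i\bigr).
\end{equation}
The correction coefficients come from the Taylor expansion at $z=0$ of
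\begin{equation}\label{eq:g}
g_\theta(z)=\left(1-\frac{qz}{1-(1-\theta)z}\right)^{t}
\frac{(1+\theta z)^{2N}}{(1+(2\theta-1)z)^{N}}=\sum_{j\ge0}g_{\theta,j}\,z^j .
\end{equation}
As we will see in~\eqref{eq:ratio}, this function is the ratio between an
eigenvalue of $Q^t$ and the corresponding eigenvalue of $\E[A(\theta)B(\theta)]$.
Put
\[
c_j(\theta)=\frac{(-1)^j\,g_{\theta,j}}{N(N-1)\cdots(N-j+1)}\quad(0\le j\le\ell),
\qquad\avg{f}=4\int_{3/8}^{5/8}f(\theta)\,d\theta .
\]
Note that $c_0=1$. With $A^{(j)}$ the $j$th derivative in $\theta$, our estimate
of $Q^t$ is the real matrix
\begin{equation}\label{eq:Qhat}
\wh Q=\sum_{j=0}^{\ell}\avg{c_j\,A^{(j)}B}.
\end{equation}

\begin{algorithm}[H]
\caption{\EFT$(s,t,T_1,\dots,T_{2N})$: sample the position after $2t$ steps}
\begin{algorithmic}[1]
\State compute the row $r=\wh Q(s,\cdot)$ from~\eqref{eq:Qhat}
\State \Return a vertex $y$ with probability proportional to $\max\{r(y),0\}$
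\end{algorithmic}
\end{algorithm}

\section{Analysis of \EFT}

\begin{lemma}\label{lm:endpoint}
Let $t\ge N$ and $q=N/t$, and let $T_1,\dots,T_{2N}$ be independent samples from
$\Tc(G_q)$. For every $s\in V$, the output of $\EFT(s,t,T_1,\dots,T_{2N})$ is within
total variation distance $3n^32^{-\ell}$ of $p^{2t}_s$.
\end{lemma}

We prove this by showing that $\wh Q$ has almost the right expectation, and that
it is always almost a stochastic matrix.

\subsection{Useful Technical Results}

The next two statements concern functions of one variable. They are proved in
Appendix~\ref{app:technical}.

\begin{claim}\label{cl:g}
For $\theta\in[3/8,5/8]$, the function $g_\theta$ is analytic on
$|z|\le N^{-1/2}$, and $|g_{\theta,j}|\le e^5N^{j/2}$ for all $j$. Consequently
$|c_j(\theta)|\le e^5(2/\sqrt N)^j$ for $j\le\ell$.
\end{claim}

\begin{lemma}\label{lm:markov}
Let $f$ and $h$ be polynomials of any degree that are bounded in absolute value by
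$a$ on the complex disc $|\theta-1/2|\le1/2$. Then for $0\le j\le\ell$,
\[
\avg{|f^{(j)}h|}\le\Lambda^j\left(\avg{|fh|}+6a^22^{-\ell}\right).
\]
\end{lemma}

We also need the properties of a single tree.

\begin{lemma}\label{lm:onetree}
For every spanning tree $T$ of $G_q$, the matrix $\Pi_T$ is stochastic and is an
orthogonal projection. If $T\sim\Tc(G_q)$, then
$\E[\Pi_T]=q\,((1+q)I-Q)^{-1}$.
\end{lemma}
\begin{proof}
The matrix $\Pi_T$ replaces a function by its degree-weighted average on each
part, which gives the first statement.

Each component of $T-\rho$ is joined to $\rho$ by exactly one edge of $T$. Call
the other end of this edge the root of the component. Given $T-\rho$, the root is
an unprimed vertex of the component, chosen with probability proportional to its
degree. Hence $\E[\Pi_T(u,v)]$ is the probability that the path in $T$ from $u$ to
$\rho$ ends with the edge $v\rho$.

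Loop erasure does not change the last edge of a walk stopped at $\rho$. By
Fact~\ref{fact:trees}, we may therefore compute this probability for the random
walk on $G_q$. From an unprimed vertex, that walk moves to $\rho$ with probability
$q/(1+q)$. Otherwise it is at an unprimed vertex again two steps later, having
moved according to $Q$. So
\[
\E[\Pi_T]=\frac q{1+q}\sum_{i\ge0}\frac{Q^i}{(1+q)^i}=q\,((1+q)I-Q)^{-1}.\qedhere
\]
\end{proof}

\subsection{The Expectation of the Estimate}

\begin{lemma}\label{lm:bias}
Under the assumptions of Lemma~\ref{lm:endpoint}, $\|\E[\wh Q]-Q^t\|\le2^{-\ell}$.
\end{lemma}
\begin{proof}
Let $M=I-\E[\Pi_1]$. The trees are independent, so
$\E[A(\theta)]=(I-\theta M)^N$ and $\E[B(\theta)]=(I-(1-\theta)M)^N$, and $A$ is
independent of $B$. Differentiating the first identity $j$ times gives
\begin{equation}\label{eq:term}
\E\bigl[c_j(\theta)A^{(j)}(\theta)B(\theta)\bigr]
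=g_{\theta,j}\,M^j(I-\theta M)^{N-j}(I-(1-\theta)M)^N .
\end{equation}
By Lemma~\ref{lm:onetree}, $M$ is a function of $Q$. It thus suffices to bound the
error on each eigenspace of $Q$, for each fixed $\theta\in[3/8,5/8]$.

Consider an eigenvalue $1-\lambda$ of $Q$, where $\lambda\in[0,1]$. The
corresponding eigenvalue of $M$ is $\mu=\lambda/(q+\lambda)\in[0,1)$. Define
\[
z=\frac{\mu}{1-\theta\mu},\qquad\phi=(1-\theta\mu)^N(1-(1-\theta)\mu)^N .
\]
The sum of~\eqref{eq:term} over $j\le\ell$ has eigenvalue
$\phi\sum_{j\le\ell}g_{\theta,j}z^j$. Substituting $\mu=z/(1+\theta z)$, we find
\[
1-\theta\mu=\frac1{1+\theta z},\qquad
1-(1-\theta)\mu=\frac{1+(2\theta-1)z}{1+\theta z},\qquad
\lambda=\frac{q\mu}{1-\mu}=\frac{qz}{1-(1-\theta)z}.
\]
Comparing with~\eqref{eq:g},
\begin{equation}\label{eq:ratio}
\phi\cdot g_\theta(z)=(1-\lambda)^t .
\end{equation}

Let $\Delta=\bigl|\phi\sum_{j\le\ell}g_{\theta,j}z^j-(1-\lambda)^t\bigr|$ and
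$y=2\sqrt N z$. By Claim~\ref{cl:g}, $|g_{\theta,j}z^j|\le e^5(y/2)^j$. Since
$t\lambda=N\lambda/q\ge N\mu$ and $\mu\ge3z/8$, both $\phi$ and $(1-\lambda)^t$
are at most
\[
e^{-N\mu}\le e^{-3\sqrt N y/16}.
\]
If $y\le1$, the Taylor series of $g_\theta$ converges at $z$,
and~\eqref{eq:ratio} gives
$\Delta\le\phi\sum_{j>\ell}e^5(y/2)^j\le e^5y^\ell\phi$. If $y>1$, the triangle
inequality gives $\Delta\le2e^5y^\ell\phi+(1-\lambda)^t$. In both cases,
\[
\Delta\le3e^5\,y^\ell e^{-3\sqrt Ny/16}
\le3e^5\left(\frac{16\,\ell}{3e\sqrt N}\right)^{\ell}\le2^{-\ell}.
\]
Here we maximized over $y\ge0$ and then used $\sqrt N\ge10^6\ell$.
\end{proof}

\subsection{Near-Nonnegativity of the Estimate}

\begin{lemma}\label{lm:positive}
For all spanning trees $T_1,\dots,T_{2N}$ of $G_q$, every row of $\wh Q$ sums to
$1$, and every entry of $\wh Q$ is at least $-2n^22^{-\ell}$.
\end{lemma}
\begin{proof}
We have $A(\theta)\mathbf1=B(\theta)\mathbf1=\mathbf1$ for all $\theta$. Hence
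$A^{(j)}(\theta)B(\theta)\mathbf1=0$ for $j\ge1$, and $\wh Q\mathbf1=\mathbf1$.

Fix $s,y\in V$. For $x\in V$ define the polynomials
\[
f_x(\theta)=A(\theta)(s,x),\qquad h_x(\theta)=B(\theta)(x,y).
\]
They are nonnegative on $[0,1]$, where all the factors in~\eqref{eq:AB} are
stochastic. These factors can also be written as $\Pi_i+(1-\theta)(I-\Pi_i)$ and
$\Pi_i+\theta(I-\Pi_i)$. On the disc $|\theta-1/2|\le1/2$ we have $|\theta|\le1$
and $|1-\theta|\le1$. Since $\Pi_i$ is an orthogonal projection, every factor has
norm at most $1$ there. By~\eqref{eq:entry}, $|f_x|,|h_x|\le\sqrt n$ on the disc.

We apply Claim~\ref{cl:g} and Lemma~\ref{lm:markov} with $a=\sqrt n$:
\begin{align*}
\sum_{j=1}^\ell\left|\avg{c_jf_x^{(j)}h_x}\right|
&\le e^5\sum_{j\ge1}\left(\frac{2\Lambda}{\sqrt N}\right)^j
\left(\avg{f_xh_x}+6n2^{-\ell}\right)\\
&=\frac{e^5}{499}\left(\avg{f_xh_x}+6n2^{-\ell}\right)
\le\frac13\avg{f_xh_x}+2n2^{-\ell}.
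\end{align*}
Therefore
\[
\wh Q(s,y)=\sum_{x\in V}\sum_{j=0}^\ell\avg{c_jf_x^{(j)}h_x}
\ge\sum_{x\in V}\left(\frac23\avg{f_xh_x}-2n2^{-\ell}\right)\ge-2n^22^{-\ell}.
\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lm:endpoint}}

\begin{proof}
Write $r=\wh Q(s,\cdot)$ as $r^+-r^-$, its positive and negative parts, and let
$\nu=\|r^-\|_1$. By Lemma~\ref{lm:positive}, $\nu\le2n^32^{-\ell}$ and
$\|r^+\|_1=1+\nu$. Given the trees, the algorithm samples from
$\bar r=r^+/(1+\nu)$, and $\|\bar r-r\|_1\le2\nu$. Its output distribution is
$\E[\bar r]$. By Lemma~\ref{lm:bias} and~\eqref{eq:entry},
\[
\|\E[\bar r]-p^{2t}_s\|_1\le\E\|\bar r-r\|_1+\|\E[r]-Q^t(s,\cdot)\|_1
\le4n^32^{-\ell}+n^{3/2}2^{-\ell}\le5n^32^{-\ell}.
\]
The total variation distance is half of the left hand side.
\end{proof}

\section{Sampling Spanning Trees}

This section proves Theorem~\ref{thm:tree}. Here $n$ is the number of vertices of
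the streamed graph $X$, which need not be connected. Set
\[
J=\lceil\log_2(4n/\delta)\rceil,\qquad K=\lceil C\log(n/\delta)\rceil
\]
for a sufficiently large constant $C$. For probabilities $\pi=(\pi_e)_{e\in X}$, a
\emph{$\pi$-sample} contains each edge $e$ of $X$ independently with probability
$\pi_e$. We call $\pi$ \emph{valid} if $\pi_e\ge\min\{1,KR_X(e)\}$ for every edge
$e$ of $X$. The next lemma follows from the methods of~\cite{KLMMS17}, and we prove
it in Appendix~\ref{app:sketch}.

\begin{lemma}\label{lm:sketch}
In one pass and $n\cdot\polylog(n/\delta)$ bits one can produce a tuple
$(\pi,S_1,\dots,S_J)$, with $\pi$ represented implicitly, that is within total
variation distance $\delta/2$ of a random tuple of the following kind: $\pi$ is
valid, and given $\pi$ the sets $S_1,\dots,S_J$ are independent $\pi$-samples.
\end{lemma}

Let $w$ denote the weights of $X\cup F$, so $w_e=1$ on $X$, and set $\pi_e=1$ on
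$F$. For an edge set $H\subseteq X\cup F$, let $H^\pi$ be the graph on all $n$
vertices with edges $H$ and weights $w_e/\pi_e$. We use the following form of the
theorem of Spielman and Srivastava~\cite{SS11}, which is a direct application of
the matrix Chernoff bound~\cite{Tro12}.

\begin{fact}\label{fact:ss}
If $\pi$ is valid and $S$ is a $\pi$-sample, then $L_{S^\pi}\succeq\frac12L_X$ with
probability at least $1-ne^{-K/8}$.
\end{fact}

\begin{algorithm}[H]
\caption{\ST: sample a spanning tree of $X\cup F$}
\begin{algorithmic}[1]
\State obtain $(\pi,S_1,\dots,S_J)$ from Lemma~\ref{lm:sketch}, and let
$Z_0\gets\emptyset$
\For{$j=1$ to $J$}
\State draw $Z_j\sim\Tc\bigl((S_j\cup F\cup Z_{j-1})^\pi\bigr)$
\Comment{fail if this graph is disconnected}
\EndFor
\State \Return $Z_J$
\end{algorithmic}
\end{algorithm}

\subsection{Stationarity and Contraction}

In the next two lemmas $\pi$ is fixed and valid.

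\begin{lemma}\label{lm:stationary}
Let $Z\sim\Tc(X\cup F)$, let $S$ be an independent $\pi$-sample, and draw
$Z'\sim\Tc((S\cup F\cup Z)^\pi)$. Then $Z'\sim\Tc(X\cup F)$.
\end{lemma}
\begin{proof}
For a spanning tree $T$ and an edge set $H\supseteq T\cup F$,
\[
\Pr[Z=T,\ S\cup F\cup Z=H]\ \propto\
\prod_{e\in T}w_e\prod_{e\in H\setminus T}\pi_e\prod_{e\notin H}(1-\pi_e)
=\Pr[S\cup F=H]\prod_{e\in T}\frac{w_e}{\pi_e}.
\]
So the conditional law of $Z$ given $S\cup F\cup Z=H$ is $\Tc(H^\pi)$. Redrawing
$Z$ from this conditional law does not change its distribution.
\end{proof}

Call $S\subseteq X$ \emph{good} if it contains every edge of $X$ with $\pi_e=1$ and
satisfies $L_{S^\pi}\succeq\frac12L_X$. A good set has the same components as $X$,
so $S\cup F$ is connected.

\begin{lemma}\label{lm:contract}
Let $S$ be good and let $Y,Y'\subseteq X\cup F$ be arbitrary. Then
$Z\sim\Tc((S\cup F\cup Y)^\pi)$ and $Z'\sim\Tc((S\cup F\cup Y')^\pi)$ can be coupled
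so that $\E|Z\triangle Z'|\le\frac12|Y\triangle Y'|$.
\end{lemma}
\begin{proof}
We can pass from $Y$ to $Y'$ by adding or removing one edge at a time, and compose
the couplings. So it suffices to couple $Z\sim\Tc(H^\pi)$ and
$Z'\sim\Tc((H+e)^\pi)$ with $\E|Z\triangle Z'|\le1/2$, whenever
$H\supseteq S\cup F$ and $e\notin H$.

As $e\notin S\cup F$, we have $e\in X$ and $\pi_e<1$. Validity gives
$\pi_e\ge KR_X(e)$. By Fact~\ref{fact:trees} and the goodness of $S$,
\[
\Pr[e\in Z']=\frac{R_{(H+e)^\pi}(e)}{\pi_e}\le\frac{R_{S^\pi}(e)}{\pi_e}
\le\frac{2R_X(e)}{\pi_e}\le\frac2K\le\frac14 .
\]
Conditioned on $e\notin Z'$, the tree $Z'$ has law $\Tc(H^\pi)$, and we set
$Z=Z'$. Conditioned on $e\in Z'$, the third part of Fact~\ref{fact:trees} lets us
draw $Z\sim\Tc(H^\pi)$ with $Z'\setminus\{e\}\subseteq Z$, so that
$|Z\triangle Z'|=2$. The expected distance is at most $2\cdot\frac14$.
\end{proof}

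\subsection{Proof of Theorem~\ref{thm:tree}}

\begin{proof}
At a cost of $\delta/2$ in total variation, assume that $(\pi,S_1,\dots,S_J)$ has
the ideal distribution in Lemma~\ref{lm:sketch}, and condition on $\pi$. Consider a
second run $Z_0^*,\dots,Z_J^*$ of \ST{} that uses the same samples but starts from
an independent $Z_0^*\sim\Tc(X\cup F)$. By Lemma~\ref{lm:stationary},
$Z_J^*\sim\Tc(X\cup F)$.

By Fact~\ref{fact:ss}, all the $S_j$ are good except with probability
$Jne^{-K/8}\le\delta/4$. For any fixed good $S_1,\dots,S_J$, couple the two runs
step by step using Lemma~\ref{lm:contract}. They start at distance less than $n$,
so
\[
\Pr[Z_J\ne Z_J^*\mid S_1,\dots,S_J]
\le\E\bigl[|Z_J\triangle Z_J^*|\bigm|S_1,\dots,S_J\bigr]\le n2^{-J}\le\delta/4 .
\]
The three errors add up to $\delta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}
We first show that \SE{} is a $(1,\e)$-endpoint sampler.

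\paragraph{Step 1: capping the length.} Let $k,k'\ge4n^3\ell$ have the same
parity. Then $P^k$ and $P^{k'}$ agree on the eigenspaces of $\pm1$, and
Claim~\ref{cl:gap} gives $\|P^k-P^{k'}\|\le e^{-\ell}$. By~\eqref{eq:entry},
line~\ref{line:cap} changes the target distribution by at most
$n^{3/2}e^{-\ell}\le\e/4$.

\paragraph{Step 2: short walks.} If $k<2N$, each step uses a sampler that is
independent of the preceding steps. The error is at most $2N\delta=\e/4$.

\paragraph{Step 3: long walks.} If $k\ge2N$, then $t\ge N$. By
Theorem~\ref{thm:tree}, the trees are jointly within distance $2N\delta=\e/4$ of
independent samples from $\Tc(G_q)$. By Lemma~\ref{lm:endpoint}, \EFT{} adds an
error of at most $3n^32^{-\ell}\le\e/4$. The last step for odd $k$ adds at most
$\delta\le\e/4$. With Step~1, the total is at most $\e$.

\paragraph{Step 4: space complexity.} We have $N=O(\log^6(n/\e))$. The algorithm
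stores $n$ counters, $2Nn$ neighbor samplers and $2N$ copies of
Theorem~\ref{thm:tree} on $2n+1$ vertices. This is $n\cdot\polylog(n/\e)$ bits.

\paragraph{Step 5: several queries.} Run $b$ independent copies with error $\e/b$,
and answer the $i$th query with the $i$th copy. That copy is independent of the
earlier answers, and hence of the query. So each answer is within $\e/b$ of the
correct distribution conditioned on the past, and the errors add up to at most
$\e$.
\end{proof}

\begin{remark}[Post-processing]
A query can be answered in the same space and in expected polynomial time. After
line~\ref{line:cap}, all edge weights are polynomially bounded above and below, so
Wilson's algorithm draws the trees efficiently. Each $c_j$ is a polynomial in
$\theta$ of degree at most $j$ with rational coefficients, so the integrand
in~\eqref{eq:Qhat} is a polynomial of degree at most $2N$. Multiplying a vector by
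$\Pi_i$ takes $O(n)$ operations. One row of $\wh Q$ therefore takes
$n\cdot\poly(N)$ operations. Rounding errors grow by a factor of at most
$2^{\poly(N)}$, so $\poly(N)$ bits per number suffice.
\end{remark}

\begin{remark}[Weights]\label{rem:weights}
Suppose that each edge is inserted and deleted together with an integer weight of
at most $W$. Write $G=\sum_i2^iG_i$ with $G_i$ simple and unweighted, and keep
degrees, neighbor samplers and the samples of Lemma~\ref{lm:sketch} separately for
each $G_i$. The bound $\Pr[e\in Z']\le2/K$ in Lemma~\ref{lm:contract} uses only the
sampled edges from the class of $e$, so it still holds. The
bounds~\eqref{eq:entry} and Claim~\ref{cl:gap} hold with $nW$ in place of $n$. The
same proof then gives space $nb\cdot\polylog(nbW/\e)$.
\end{remark}

\section{Digraph Lower Bound}\label{sec:lb}

In the Indexing problem, Alice holds a uniformly random $x\in\{0,1\}^m$ and Bob
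holds an independent uniformly random index $\iota\in[m]$. Alice sends one message,
and Bob guesses $x_\iota$. Success with any constant probability above $1/2$
requires $\Omega(m)$ bits, even with shared randomness; see~\cite{KKP22} for a
proof.

\subsection{Encoding Indexing in a Random Order Stream}

The following reduction is a variant of those in~\cite{CCM16,KKP22}. Consider
graphs $G_{x,\iota}$ whose edges are indexed by a common set of \emph{slots}. We
call the family an \emph{encoding} if it has the following form.
\begin{itemize}
\item There are $m$ data slots, and the edge in data slot $i$ depends only on $i$
and $x_i$.
\item All other slots are control slots, and each has a default edge. For each
$\iota$ there are two special control slots, whose edges depend only on $\iota$.
The remaining control slots hold their default edges.
\end{itemize}

\begin{lemma}\label{lm:encoding}
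Suppose that for all $x$ and $\iota$, an algorithm that reads the graph
$G_{x,\iota}$ of an encoding in random order outputs $x_\iota$ with probability at
least $0.94$. Then it uses $\Omega(m)$ bits.
\end{lemma}
\begin{proof}
The players use shared randomness to give every slot a timestamp. Call a slot
early if its timestamp is below $1/2$, and late otherwise. Alice feeds the early
slots to the algorithm in order, using $x$ for data slots and default edges for
control slots. She sends the memory state to Bob.

Let $\mathcal E$ be the event that data slot $\iota$ is early and both special slots
of $\iota$ are late. It has probability $1/8$. If it fails, Bob guesses at random.
If it holds, he feeds in the late slots, using fresh random bits for the data
slots, and returns the output of the algorithm.

Let $x'$ agree with $x$ on the early data slots and with the fresh bits on the late
ones. Then $x'$, $\iota$ and the timestamps are independent. On $\mathcal E$, the
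algorithm reads exactly $G_{x',\iota}$ in timestamp order, and
$x'_\iota=x_\iota$. So the probability that $\mathcal E$ holds and Bob is wrong is
at most $0.06$. He succeeds with probability at least
$\frac78\cdot\frac12+\frac18-0.06>0.502$.
\end{proof}

\subsection{Graph Distribution}

Assume that $n$ is large. Let $n_1=\lfloor n/1000\rfloor$ and
$n_2=\min\{n_1,\lfloor k/30\rfloor\}$. We view $x$ as an $n_1\times n_2$ matrix and
write $\iota=(i^*,j^*)$.

\paragraph{Vertices.} There is a hub $h$, a row vertex $a_i$ for each $i\in[n_1]$,
column vertices $c_{j,0},c_{j,1}$ for each $j\in[n_2]$, and two sink vertices
$z,z'$. All other vertices are sources. They make up at least a $0.995$ fraction of
the graph.

\paragraph{Data slots.} Slot $(i,j)$ holds the edge $a_i\to c_{j,x_{ij}}$.

\paragraph{Control slots.} Every vertex other than the $a_i$ has one out-edge, held
in a control slot. By default, sources and column vertices point to $h$, the hub
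points to $a_1$, and $z$ and $z'$ point to each other. The special slots are those
of $h$ and $c_{j^*,1}$. They hold $h\to a_{i^*}$ and $c_{j^*,1}\to z$.

\subsection{Proof of Theorem~\ref{thm:directed}}

\begin{proof}
A walk from a source reaches $h$ in one step. It then makes laps of three steps:
to $a_{i^*}$, to $c_{j,x_{i^*j}}$ for a uniformly random $j$, and onward. If
$x_{i^*j^*}=0$, every lap returns to $h$. If $x_{i^*j^*}=1$, each lap enters
$\{z,z'\}$ with probability $1/n_2$, and the walk then stays there. There is time
for $\lfloor(k-1)/3\rfloor\ge9n_2$ laps.

So the indicator that the walk from a uniform vertex ends in $\{z,z'\}$ equals
$x_\iota$ except with probability $0.005+e^{-9}<0.01$. A sampler with error $1/20$
thus determines $x_\iota$ with probability at least $0.94$. By
Lemma~\ref{lm:encoding}, it uses $\Omega(n_1n_2)=\Omega(n\min\{k,n\})$ bits.
\end{proof}

\appendix

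\section{Omitted Proofs of Technical Results}\label{app:technical}

\begin{proof}[Proof of Claim~\ref{cl:g}]
Let $|z|\le N^{-1/2}\le1/10$. No denominator in~\eqref{eq:g} vanishes there. Put
$\lambda=qz/(1-(1-\theta)z)$. Since $tq=N$, $q\le1$ and
$|1-(1-\theta)z|\ge15/16$, we have
\[
|\lambda|\le\tfrac12,\qquad|t\lambda-Nz|\le N|z|^2,\qquad t|\lambda|^2\le2N|z|^2 .
\]
Using $|\log(1+w)-w|\le|w|^2$ for $|w|\le1/2$, we obtain
\begin{align*}
|t\log(1-\lambda)+Nz|&\le3N|z|^2,\\
|2N\log(1+\theta z)-2N\theta z|&\le N|z|^2,\\
|N\log(1+(2\theta-1)z)-N(2\theta-1)z|&\le N|z|^2 .
\end{align*}
The linear terms cancel, as $-Nz+2N\theta z-N(2\theta-1)z=0$. Hence
$|g_\theta(z)|\le e^{5N|z|^2}\le e^5$, and Cauchy's estimate gives
$|g_{\theta,j}|\le e^5N^{j/2}$. For $j\le\ell\le N/2$, the denominator of $c_j$ is
at least $(N/2)^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:markov}]
Let $\mathcal I=[3/8,5/8]$, and let $\|\cdot\|_\infty$ denote the maximum absolute
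value on $\mathcal I$.

\paragraph{Low degree.} We first show that for polynomials $u,v$ of degree at most
$\ell$,
\begin{equation}\label{eq:lowdeg}
\avg{|u'v|}\le\Lambda\avg{|uv|}.
\end{equation}
Markov's inequality~\cite{BE95} says that a complex polynomial $\psi$ of degree at
most $m$ satisfies $\|\psi'\|_\infty\le(2m^2/|\mathcal I|)\|\psi\|_\infty$. For
$m=2\ell$ the factor is $32\ell^2$. So $|\psi|\ge\|\psi\|_\infty/2$ on a subinterval
of $\mathcal I$ of length $1/(64\ell^2)$, and
\[
\|\psi\|_\infty\le128\,\ell^2\int_{\mathcal I}|\psi| .
\]
Let $\zeta\in\mathbb C$. The points of $\mathcal I$ within distance $1/(512\ell^2)$
of $\zeta$ have measure at most $1/(256\ell^2)$, so they contribute at most half of
$\int_{\mathcal I}|\psi|$. Integrating over the other points gives
\begin{equation}\label{eq:root}
\avg{|(\theta-\zeta)\psi|}\ge\frac{\avg{|\psi|}}{1024\,\ell^2}.
\end{equation}
If $u$ is constant, \eqref{eq:lowdeg} is trivial. Otherwise
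$u'v=\sum_\zeta uv/(\theta-\zeta)$, where the sum is over the at most $\ell$ roots
of $u$, with multiplicity. Each summand is a polynomial of degree at most $2\ell$.
Applying~\eqref{eq:root} to each of them proves~\eqref{eq:lowdeg}.

\paragraph{Arbitrary degree.} Let $u$ and $v$ be the Taylor polynomials of degree
$\ell$ of $f$ and $h$ at $1/2$. By Cauchy's estimate, the $i$th Taylor coefficients
of $f$ and $h$ are at most $a2^i$ in absolute value. On the disc
$|\theta-1/2|\le1/4$ we therefore have
\[
|f-u|,\ |h-v|\le a2^{-\ell},\qquad|u|\le2a .
\]
This disc contains the disc of radius $1/8$ around any point of $\mathcal I$. For
$j\le\ell$ we have $j!\,8^j\le\Lambda^j$, so Cauchy's estimate gives
$|(f-u)^{(j)}|\le\Lambda^ja2^{-\ell}$ and $|u^{(j)}|\le2a\Lambda^j$ on $\mathcal I$.
Hence, on $\mathcal I$ and for $0\le j\le\ell$,
\begin{equation}\label{eq:trunc}
|f^{(j)}h-u^{(j)}v|\le|(f-u)^{(j)}|\,|h|+|u^{(j)}|\,|h-v|\le3a^2\Lambda^j2^{-\ell}.
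\end{equation}
We use~\eqref{eq:trunc}, then~\eqref{eq:lowdeg} $j$ times, and
then~\eqref{eq:trunc} with $j=0$:
\[
\avg{|f^{(j)}h|}\le\Lambda^j\avg{|uv|}+3a^2\Lambda^j2^{-\ell}
\le\Lambda^j\left(\avg{|fh|}+6a^22^{-\ell}\right).\qedhere
\]
\end{proof}

\section{Sampling by Effective Resistance in the Stream}\label{app:sketch}

We prove Lemma~\ref{lm:sketch} with the edge recovery method of~\cite{KLMMS17}. We
spell out the argument because we need the joint distribution of the samples, and
not just their spectral properties. We use three known tools.
\begin{itemize}
\item \emph{Sparsification}~\cite{KLMMS17}. In one pass with deletions and
$n\cdot\polylog n$ bits, one can compute a weighted graph with $O(n\log n)$ edges
whose Laplacian, with probability at least $0.9$, lies between $0.99L_X$ and
$1.01L_X$.
\item \emph{CountSketch}~\cite{CCF04}. For vectors of dimension at most $n^2$, there
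is a random $\{0,\pm1\}$ matrix $\Phi$ with $O(\gamma^{-2}\log(1/\beta))$ rows,
described by $O(\log(n/\gamma)\log(1/\beta))$ bits, with the following property. For
each fixed vector $z$, any given coordinate can be estimated from $\Phi z$ to within
$\gamma\|z\|_2$ with probability $1-\beta$.
\item \emph{Nisan's generator}~\cite{Nis92}. Consider a computation with $\sigma$
bits of state that reads $m\le2^\sigma$ random bits once, in order. These bits can
be generated from a seed of $O(\sigma\log m)$ bits, changing the distribution of the
final state by at most $2^{-\sigma}$ in total variation. Any one of them can be
computed from the seed in space $O(\sigma)$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lm:sketch}]
We choose the probabilities from one sketch and recover the samples from an
independent one.

\paragraph{The probabilities.} Run $O(\log(1/\delta))$ copies of the sparsifier, and
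keep one whose Laplacian is within a factor $1.1$ of more than half of the copies.
Except with probability $\delta/8$, more than half of the copies are correct. In
that case such a copy exists, and it is within a factor $1.1$ of a correct one.
Scaling it by $0.8$ gives a Laplacian $\wt L$ with
\[
\tfrac12L_X\preceq\wt L\preceq L_X .
\]
We condition on such an $\wt L$. It has the same components as $X$, so pairs that
lie in different components can be discarded.

For any other pair $e=uv$, let $x_e=\wt L^+(\mathbf1_u-\mathbf1_v)$ and
$\wt R_e=x_e(u)-x_e(v)$. Then $1/n\le R_X(e)\le\wt R_e\le2R_X(e)$. Let
$\pi_e=2^{-i(e)}$ be the smallest power of two that is at least
$\min\{1,K\wt R_e\}$. Thus $\pi$ is valid and is determined by $\wt L$. Moreover,
$0\le i(e)\le\log_2n$ and $\pi_e\le2K\wt R_e$.

\paragraph{The samples.} For $j\in[J]$ and $0\le i\le\log_2n$, let $\Omega_{j,i}$
contain each pair of vertices independently with probability $2^{-i}$. For now,
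these sets are fully random and independent. Then
\[
S_j=\{e\in X: e\in\Omega_{j,i(e)}\},\qquad j\in[J],
\]
are independent $\pi$-samples. Since $\sum_{e\in X}R_X(e)<n$, we have
$\E|S_j|\le4Kn$. By a Chernoff bound, $|S_j|\le8Kn$ except with probability
$e^{-K}$.

Let $\nabla_{j,i}$ be the matrix with a row for each pair $uv$, equal to
$\mathbf1_u-\mathbf1_v$ if $uv\in X\cap\Omega_{j,i}$ and to zero otherwise. During
the stream we maintain $\Phi\nabla_{j,i}$, where $\Phi$ is a CountSketch with
$\gamma=1/(9\sqrt K)$ and $\beta=e^{-K}$. These matrices are linear in the edge
indicators of $X$. Each has $n$ columns and $O(K^2)$ rows, with integer entries of
absolute value at most $n$.

\paragraph{Recovery.} To decide whether $e\in S_j$, consider
$z=\nabla_{j,i(e)}x_e$. We can compute $\Phi z$ from the sketch. The coordinate
$z_e$ equals $\wt R_e$ if $e\in S_j$, and $0$ otherwise.

By the maximum principle for $\wt L$, the vector $x_e$ changes by at most $\wt R_e$
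across any edge of $X$. So $\|z\|_2^2/\wt R_e^2$ is a sum of independent variables
in $[0,1]$, with mean
\[
\frac{\pi_e\,x_e^\top L_Xx_e}{\wt R_e^2}\le\frac{2\pi_e}{\wt R_e}\le4K .
\]
It is at most $8K$ except with probability $e^{-K}$. In that case, except with
probability $e^{-K}$, CountSketch estimates $z_e$ to within
$\gamma\sqrt{8K}\,\wt R_e<\wt R_e/3$, which decides membership. By a union bound over
all pairs and all $j$, every $S_j$ is small and is recovered exactly, except with
probability $\delta/8$. The constants leave room to compute $x_e$ only to inverse
polynomial accuracy, which an iterative solver does within our space bound.

\paragraph{Storing the random sets.} We use the reordering argument of
Indyk~\cite{Ind06}. Fix $X$ and $\Phi$. By linearity, the matrices
$\Phi\nabla_{j,i}$ could also be computed by going through the pairs in a fixed
order and reading the random bits of each pair once. This computation has
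$n\cdot\polylog(n/\delta)$ bits of state. With a seed of $n\cdot\polylog(n/\delta)$
bits, Nisan's generator therefore changes the joint distribution of these matrices
by at most $\delta/8$. Recovery uses only these matrices, $\Phi$ and $\wt L$, so the
distribution of its output changes by at most $\delta/8$ as well. The total error is
less than $\delta/2$.
\end{proof}

\section{Proof of Corollary~\ref{cor:apps}}\label{app:cor}

\begin{proof}
Run $b=O(\e^{-2}\log n)$ independent copies of \SE{} with error $\e/2$. Answering a
query does not modify the stored data, so we can ask every copy the query $(u,k)$
for every $u\in V$, and store the $nb$ answers.

Fix $u$ and a set $Y'$ that is either $Y$ or a singleton. The $b$ answers for $u$
are independent, and each lies in $Y'$ with probability $p^k_u(Y')\pm\e/2$. By
Hoeffding's inequality, the fraction of them in $Y'$ is within $\e$ of $p^k_u(Y')$,
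except with probability $1/(4n^3)$.

For PageRank we do the same, drawing the length of each query independently so that
it equals $j$ with probability $\alpha(1-\alpha)^j$. A union bound over the
$2n(n+1)$ estimates completes the proof.
\end{proof}

\section{Lower Bounds for Undirected Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Assume that $n$ is large, and let $n_1=\lfloor n/1000\rfloor$.

\paragraph{One walk from a random vertex.} Take two disjoint cliques $C_0,C_1$ on
$n_1$ vertices each, with distinguished vertices $c_0\in C_0$ and $c_1\in C_1$. Add
vertices $a_1,\dots,a_{n_1}$ and a hub $h$, and attach every remaining vertex to $h$
as a leaf. Data slot $i$ holds the edge $a_ic_{x_i}$. One special slot holds
$ha_\iota$, with default $ha_1$. The other special slot is any fixed edge. This is an
encoding in the sense of Section~\ref{sec:lb}.

With probability at least $0.995$, the walk starts at a leaf of $h$. The component
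of $h$ contains $C_{x_\iota}$ and avoids the other clique. It is not bipartite, and
$C_{x_\iota}$ has a $1-O(1/n)$ fraction of its volume. By Claim~\ref{cl:gap}, after
$k\ge n^4$ steps the walk is within $o(1)$ of the stationary distribution of the
component. So the walk ends in $C_{x_\iota}$ with probability at least $0.99$, and
the output of the algorithm lies there with probability at least $0.94$.
Lemma~\ref{lm:encoding} gives the bound $\Omega(n)$.

\paragraph{Many queries.} Let $n_2=\min\{b,n_1\}$. Alice encodes
$x\in\{0,1\}^{n_1\times n_2}$ by the undirected edges $a_ic_{j,x_{ij}}$. To avoid
isolated vertices, she also joins one further vertex to all vertices other than the
$a_i$. She runs the sampler on these edges in random order and sends its state to
Bob, who makes the query $(a_{i^*},1)$ a total of $b$ times.

With exact samples, he would never see $c_{j^*,1-x_{i^*j^*}}$, and he would see
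$c_{j^*,x_{i^*j^*}}$ with probability at least $1-1/e$. He therefore recovers
$x_{i^*j^*}$ with probability at least $1-1/e-1/20>0.58$. By the lower bound for
Indexing, the state has $\Omega(n_1n_2)=\Omega(n\min\{b,n\})$ bits.
\end{proof}

\end{document}
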